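\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{example}[thm]{Example}
\newtheorem{alg}[thm]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\XX{{\mathcal X}}
\def\ee{\epsilon}
\def\stops{{\sf stops}}
\def\exits{{\sf exits}}
\def\slice{{\sf slice}}
\def\Cox{\hfill$\Box$\medskip}
\def\Pf{\noindent{\sc Proof:} }

\begin{document}

\begin{center}
{\large\bf Algebraic ascent paths and roadmaps with exponent linear in the dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $S\subseteq\R^n$ be a semi-algebraic set defined by $s$ polynomials of
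degree at most $d$. A roadmap is a curve in $S$ whose intersection with each
connected component of $S$ is nonempty and connected. In the known bounds for
the degree of a roadmap, and for the cost of constructing one, the exponent of
$d$ is of order $n^2$ in general and of order $n\log n$ for smooth varieties.
We reduce it to $O(n)$, which is the best possible order. Two points in one
component of a compact real algebraic set are joined in the set along an
algebraic curve of degree $2^{O(n^2)}d^{2n-2}$, and degree $d^{n-1}$ can be
necessary. For arbitrary $S$, a roadmap can be computed with
$2^{O(n^2)}(sd)^{O(n)}$ operations. The curves are assembled from ascent paths.
\end{abstract}

\noindent Subject class: 14P10, 14Q30, 68W30

\section{Introduction}

Let $S\subseteq\R^n$ be given by a Boolean combination of sign conditions on
$s$ polynomials of degree at most $d$, where $d\geq2$, and let $Q\subseteq S$
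be finite. A \textbf{roadmap} for $(S,Q)$ is a semi-algebraic subset of $S$ of
dimension at most one that contains $Q$ and meets each connected component of
$S$ in a nonempty connected set. (This is the form of the definition used
in~\cite{PSS}.) Roadmaps were introduced by Canny~\cite{Canny} for motion
planning, where one must produce the path between two configurations.

The set $S$ has $(O(sd))^n$ components, and a point in each can be found with
$(sd)^{O(n)}$ operations~\cite{BPR}. It is a long-standing question whether
the exponent of $d$ can be made linear in $n$ for roadmaps too; this goal
motivates the series~\cite{SS11,BRSS,BR,SS17,PSS}. For general $S$ the best
bound is $s^{n+1}d^{O(n^2)}$~\cite{BPR00}, and the order of the exponent has
not changed since~\cite{Canny}. For algebraic sets it was lowered to
$O(n^{3/2})$ in~\cite{SS11,BRSS}, and Basu and Roy~\cite{BR} reached the cost
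$(n^{\log n}d)^{O(n\log^2n)}$. For smooth complete intersections of dimension
$m$ there are Monte Carlo algorithms of cost $(nd)^{O(n\log m)}$, due to Safey
El Din and Schost~\cite{SS17} in the bounded case and to Pr\'ebet, Safey El
Din and Schost~\cite{PSS} in general.

The obstacle is geometric as well as algorithmic. D'Acunto and
Kurdyka~\cite{DK} join points of an algebraic set in the unit ball by paths of
length $O_n(d^{n-1})$, but these paths are made of gradient trajectories,
which are not algebraic. To our knowledge, the only bounds on the degree of an
algebraic connecting path are those that come from the algorithms above.

This paper shows that a linear exponent suffices for both problems. On a
compact real algebraic set, with any singularities, degree
$2^{O(n^2)}d^{2n-2}$ is enough to connect two points of a component
(Theorem~\ref{th:degree}). The exponent of $d$ is within a factor of two of
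the truth (Example~\ref{eg:lower}). For an arbitrary semi-algebraic set, a
roadmap can be computed with $2^{O(n^2)}(sd)^{O(n)}$ operations
(Theorem~\ref{th:main}). All implied constants are absolute. The cost is
therefore $(sd)^{O(n)}$ whenever $sd\geq2^n$. We do not remove the factor
$2^{O(n^2)}$, and we return to it at the end.

The method comes from DeVries, van der Hoeven and Pemantle~\cite{DHP}, whose
subject is coefficient asymptotics. They locate the height at which two
components of a superlevel set merge by climbing out of each saddle. Any
ascending path will do, and a path may be abandoned once it comes to a higher
saddle, which has been dealt with already. We use these two freedoms to make
the paths algebraic and to make them end, after at most $n$ arcs, in a finite
set that is fixed in advance. Ascent by true gradient flow is used for
connectivity in~\cite{HRSS}. Our arcs are slices of varieties through special
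points, as in~\cite{Canny,SS11}. Those algorithms find new special points in
each slice, so that the counts multiply from level to level. Here one set of
special points serves all levels. The varieties are cut out by iterated
Jacobians, as in Khovanskii's method~\cite{Kh}, and they divide a manifold
according to the direction of its tangent space, an idea found in~\cite{Ku}.

Section~\ref{sec:background} collects the standard results that we use. The
construction is in Section~\ref{sec:ident}. We define a tower of auxiliary
varieties, build the ascent paths (Proposition~\ref{pr:ascent}), and show that
they detect every merger of components (Proposition~\ref{pr:merge}).
Section~\ref{sec:computation} turns this into an algorithm, first for compact
algebraic sets (Algorithm~\ref{alg:1}) and then in general
(Algorithm~\ref{alg:2}).

\section{Background} \label{sec:background}

Nothing in this section is new. Section~\ref{ss:tools} is needed only for the
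algorithms.

\subsection{Components, degrees and limits} \label{ss:geometry}

The following facts are in~\cite[Chapters~3, 5 and~7]{BPR}. A semi-algebraic
set has finitely many connected components, and each is semi-algebraically
path connected. In particular, a discrete semi-algebraic set is finite. The
realizations of the sign conditions on $r$ polynomials of degree at most
$\kappa$ in $n$ variables have $(O(r\kappa))^n$ components in all. A bounded
semi-algebraic function on an interval has one-sided limits.

Limits of nonempty compact sets are taken in the Hausdorff metric. A uniformly
bounded sequence has a convergent subsequence, and a limit of connected sets
is connected. A uniformly bounded semi-algebraic family $\Gamma_\zeta$
converges as $\zeta\downarrow0$, because ${\rm dist}(x,\Gamma_\zeta)$
converges for each $x$. Its limit is the fiber at $\zeta=0$ of the closure of
$\{(x,\zeta):\zeta>0,\ x\in\Gamma_\zeta\}$, so it is semi-algebraic.

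Complex algebraic curves are allowed to be reducible. The first part of the
next lemma is B\'ezout's inequality~\cite[Chapter~8]{Fu}. The second follows
from compactness of the Chow varieties of projective
space~\cite[Chapter~4]{GKZ}.

\begin{lem}[degrees] \label{lem:degrees}
(i) The degrees of the irreducible components of the complex zero set of $k$
polynomials of degree at most $\kappa$ sum to at most $\kappa^k$.
(ii) A limit of compact sets, each lying on a complex algebraic curve of degree
at most $D$, lies on such a curve. \Cox
\end{lem}

\subsection{Sampling and elimination} \label{ss:tools}

Input polynomials have integer coefficients of at most $\tau$ bits. A
computation has \textbf{cost} $N$ if it uses at most $N$ arithmetic operations
and comparisons, on integers of at most $\tau N$ bits. A point is given by a
real univariate representation
\begin{equation} \label{eq:rur}
\big(f_1(\theta)/f_0(\theta),\ldots,f_n(\theta)/f_0(\theta)\big),
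\qquad f(\theta)=0,
\end{equation}
where the root $\theta$ is specified by the signs of the derivatives of $f$.
The degree of the representation is the largest degree of these polynomials.

\begin{thm}[{\cite[Chapter~13 and Theorem~14.16]{BPR}}] \label{th:tools}
Let $r$ polynomials of degree at most $\kappa\geq2$ be given.
\begin{enumerate}
\item[(i)] If they have $n$ variables, one can compute at cost
$(r\kappa)^{O(n)}$ a finite set that meets every component of the realization
of every sign condition, together with the signs at its points. The
representations have degree $\kappa^{O(n)}$.
\item[(ii)] Consider a formula in these polynomials with $\ell\geq1$ free
variables and a bounded number of quantifier blocks, of sizes
$k_1,\ldots,k_\omega$. An equivalent quantifier-free formula can be computed at
cost $(r\kappa)^{O(\ell k_1\cdots k_\omega)}$. The same expression bounds the
number and degrees of its polynomials. \Cox
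\end{enumerate}
\end{thm}

As in~\cite{BPR}, we also apply~(i) over $\Z[\zeta]$ and $\Z[\delta,\ee]$,
where $\zeta$ and $\ee\ll\delta$ are positive infinitesimals. Degrees in the
infinitesimals then grow by a factor $\kappa^{O(n)}$, and the cost is
multiplied by a fixed power of these degrees. A run makes only finitely many
sign tests. Its output is therefore valid for all sufficiently small real
$\zeta>0$, or for all small $\delta>0$ and all $\ee>0$ that are small in terms
of $\delta$. When the total number of variables is bounded, quantifier
elimination and cylindrical decomposition have polynomial
cost~\cite[Chapter~11]{BPR}.

\section{Identifying the roadmap} \label{sec:ident}

Let $n\geq2$. The height function is $h(x):=x_1$. For $X\subseteq\R^n$ we
write $X^{\geq c}$ and $X^{>c}$ for the parts of $X$ on which $h\geq c$ and
$h>c$. The goal of this section is the following result. Its control of
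heights will later let us handle inequalities and unbounded sets.

\begin{thm}[degree of connecting curves] \label{th:degree}
Let $V\subseteq\R^n$ be a compact set defined by real polynomial equations of
degree at most $d$, and let $Q\subseteq V$ be finite and nonempty. There is a
complex algebraic curve $\XX\subseteq\C^n$ of degree at most
$$2^{O(n^2)}\,(|Q|+d^n)\,d^{n-2}$$
such that, for every $c\in\R$, any two points of $Q$ in the same component of
$V^{\geq c}$ are joined by a path in $\XX\cap V^{\geq c}$.
\end{thm}

\begin{example}[a lower bound] \label{eg:lower}
Let $d$ be even, and define $V$ by $x_1^d+x_2^d=1$ and $x_{i+1}=x_i^d$ for
$2\leq i<n$. Then $V$ is a topological circle. The complex curve with these
equations is irreducible, and $x_n$ takes a generic value on it $d^{n-1}$
times. Any algebraic curve containing an arc of $V$ therefore has degree at
least $d^{n-1}$.
\end{example}

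\subsection{The tower}

After scaling, $V$ lies in the open cube $U:=(-1,1)^n$. Let $F$ be the sum of
the squares of its equations. For $1\leq k\leq n$ choose affine functions
\begin{equation} \label{eq:phi}
\phi_k(x):=\frac1{2n}\Big(1+b_{k0}+\sum_{i=1}^nb_{ki}x_i\Big),
\qquad 0\leq b_{ki}\leq\frac1{2n+2}\,.
\end{equation}
They satisfy $0<\phi_k<1/n$ on $\overline U$. For $\zeta>0$ put
$$g_1:=F-\zeta\phi_1,\qquad T:=\{x\in U:g_1(x)\leq0\}.$$
We take $\zeta$ so small that $F>\zeta$ on $\partial U$. Then $g_1>0$ on
$\partial U$, the set $T$ is compact, and $V\subseteq T$.

\begin{defns} \label{def:tower}
A \textbf{word} $\alpha$ is a sequence of distinct elements of
$\{2,\ldots,n\}$, and $Y_\alpha$ is the set of elements it omits. To a word of
length $k-1$ we attach polynomials $g_1,\ldots,g_k$ and a set $M_\alpha$. The
empty word has the polynomial $g_1$ and the compact set
$M_\emptyset:=\{x\in U:g_1=0\}$. Given the data of $\alpha$, define for
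$j\in Y_\alpha$
$$J_{\alpha,j}:=\det\Big(\frac{\partial g_i}{\partial x_l}\Big)
_{1\leq i\leq k,\ l\in\alpha j},\qquad
W_\alpha:=\sum_{j\in Y_\alpha}J_{\alpha,j}^2,\qquad
C_\alpha:=\{x\in M_\alpha:W_\alpha=0\}.$$
The word $\alpha j$ inherits $g_1,\ldots,g_k$, and we set
\begin{equation} \label{eq:child}
g_{k+1}:=J_{\alpha,j}^2-\phi_{k+1}W_\alpha,\qquad
M_{\alpha j}:=\{x\in M_\alpha\setminus C_\alpha:g_{k+1}=0\}.
\end{equation}
Let $\stops$ be the union of all the $C_\alpha$. The tower is
\textbf{admissible} if $\stops$ is finite. For $j\in Y_\alpha$ and
$z\in\R^n$, define
$$\slice(\alpha,j,z):=\{x\in M_\alpha:\ J_{\alpha,j}(x)\neq0,\
x_i=z_i\mbox{ for all }i\in Y_{\alpha j}\}.$$
\end{defns}

Three remarks follow directly from the definitions. First, $M_\alpha$ is
relatively open in the zero set of $g_1,\ldots,g_k$. By the implicit function
theorem, each slice is empty or is a one-dimensional manifold on which $h$ is a
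local coordinate. Second, if $Y_\alpha=\{j\}$ then
$g_{k+1}=(1-\phi_{k+1})W_\alpha$, so $M_{\alpha j}$ is empty. Third,
$\deg g_{k+1}\leq2\sum_{i\leq k}\deg g_i$, so every polynomial above has degree
at most
$$\kappa:=3^nd.$$
There are at most $n!$ words, and each $C_\alpha$ is defined by a sign
condition on $O(n)$ polynomials. An admissible tower therefore has
\begin{equation} \label{eq:count}
|\stops|\leq2^{O(n^2)}d^n.
\end{equation}

\begin{example}
To see the purpose of~\eqref{eq:child}, suppose that $n=3$ and that part of
$M_\emptyset$ is the thin cylinder $(x_2-x_1)^2+(x_3-x_1)^2=\rho^2$. An arc on
it with $x_2$ or $x_3$ constant gains at most $2\rho$ in height. A path made of
such arcs needs on the order of $1/\rho$ of them, a number not bounded in terms
of the degree. If $\phi_2$ is constant, however, the set $M_{(2)}$ consists of
four rulings of the cylinder. After reaching one of them we can climb the whole
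cylinder in a single arc.
\end{example}

\begin{lem}[generic towers] \label{lem:generic}
Fix $\zeta$. For almost every $b=(b_{ki})$ the tower is admissible, and each
$v\in C_\emptyset$ lies in the closure of at most two components of
$T^{>h(v)}$.
\end{lem}

\Pf Let $\alpha$ have length $k-1$, let $j\in Y_\alpha$, and fix
$\phi_1,\ldots,\phi_k$. Put $Y:=Y_{\alpha j}$. The set
$O:=\{x\in M_\alpha:J_{\alpha,j}\neq0\}$ is a manifold on which $x_1$ and the
$x_i$ with $i\in Y$ are local coordinates. Write $\partial_i$ for the partial
derivatives in these coordinates, and put $\psi:=J_{\alpha,j}^2/W_\alpha$.
Since $\phi_{k+1}>0$, we have $M_{\alpha j}=\{x\in O:\psi=\phi_{k+1}\}$. On
this set the Schur complement formula gives
$$J_{\alpha j,i}=J_{\alpha,j}\,\partial_ig_{k+1}
=J_{\alpha,j}\,W_\alpha\,\partial_i(\psi-\phi_{k+1}),\qquad i\in Y.$$
Write $\phi_{k+1}=a_0+\sum_{i\in Y}a_ix_i+\tilde\phi$, where $\tilde\phi$ is
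linear in the other variables. Fix $\tilde\phi$ and put
$\chi:=\psi-\tilde\phi$. Then $C_{\alpha j}$ is the fiber over
$(a_0,(a_i)_{i\in Y})$ of the map
\begin{equation} \label{eq:legendre}
O\to\R^{1+|Y|},\qquad
x\mapsto\Big(\chi-\sum_{i\in Y}x_i\partial_i\chi,\
(\partial_i\chi)_{i\in Y}\Big).
\end{equation}
Source and target have the same dimension. By Sard's theorem almost every value
is regular. Its fiber is discrete and semi-algebraic, hence finite. The same
argument applies to $C_\emptyset$, with $O=U$, $Y=\{2,\ldots,n\}$,
$\psi=F/\zeta$ and the function $\phi_1$. Fubini's theorem now proves the first
claim.

The Jacobian of~\eqref{eq:legendre} is
$\partial_1\chi\cdot\det(\partial_i\partial_l\chi)_{i,l\in Y}$. So for almost
every $b$, near each $v\in C_\emptyset$ the set $M_\emptyset$ is a graph
$x_1=h(v)+p(x_2,\ldots,x_n)$, where $p$ has a nondegenerate critical point with
value $0$. If $T$ lies above the graph, then $T^{>h(v)}$ has one local
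component at $v$. If $T$ lies below, the local components correspond to those
of $\{p>0\}$, and by the Morse lemma there are at most two. \Cox

\subsection{Ascent paths}

An \textbf{ascent path} is a nonconstant path along which $h$ is strictly
increasing.

\begin{lem}[one step] \label{lem:step}
Let $p\in M_\alpha\setminus C_\alpha$. For some $j\in Y_\alpha$ there is an
ascent path in the closure of $\slice(\alpha,j,p)$ from $p$ to a point of
$M_{\alpha j}\cup\stops$.
\end{lem}

\Pf Let $\alpha$ have length $k-1$. Choose $j$ to maximize
$J_{\alpha,j}(p)^2$, and let $g_{k+1}$ be as in~\eqref{eq:child}. Since
$W_\alpha(p)>0$ and $\phi_{k+1}<1/n$, we have $g_{k+1}(p)>0$. Let $A$ be the
component containing $p$ of $\slice(\alpha,j,p)\cap\{g_{k+1}>0\}$. It is a
connected one-dimensional manifold with local coordinate $h$, so $h$ maps it
homeomorphically onto a bounded open interval. The inverse map is bounded and
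semi-algebraic. It has a limit $p'\notin A$ at the upper end of the interval,
and this gives an ascent path from $p$ to $p'$.

The point $p'$ lies in the compact set $M_\emptyset$, and $g_1,\ldots,g_k$
vanish there. Suppose that $p'\notin\stops$. Applying~\eqref{eq:child} to the
successive prefixes of $\alpha$ shows that $p'\in M_\alpha\setminus C_\alpha$.
By continuity $g_{k+1}(p')\geq0$. Strict inequality would force
$J_{\alpha,j}(p')\neq0$ and hence $p'\in A$. Thus $g_{k+1}(p')=0$, and
$p'\in M_{\alpha j}$. \Cox

For $z\in T$, let $\Gamma(z)$ be the union of the set
$\{x\in T:x_i=z_i\mbox{ for }i\geq2\}$ and the closures of all the sets
$\slice(\alpha,j,z)$. It is a compact subset of $T$, of dimension at most one,
that contains $z$.

\begin{pr}[ascent to a stop] \label{pr:ascent}
From every $z\in T\setminus C_\emptyset$ there is an ascent path in $\Gamma(z)$
that ends in $\stops$.
\end{pr}

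\Pf If $g_1(z)<0$, increase $x_1$ until $g_1$ first vanishes. In either case we
are now at a point $p$ that satisfies
\begin{equation} \label{eq:invariant}
p\in M_\alpha,\qquad p_i=z_i\ \mbox{ for all }i\in Y_\alpha,
\end{equation}
with $\alpha=\emptyset$. If $p\in C_\alpha$, stop. Otherwise apply
Lemma~\ref{lem:step}. By~\eqref{eq:invariant},
$\slice(\alpha,j,p)=\slice(\alpha,j,z)$, so the new arc lies in $\Gamma(z)$.
Its endpoint either lies in $\stops$, and we stop, or
satisfies~\eqref{eq:invariant} for $\alpha j$, and we repeat. The process ends
because $M_\alpha$ is empty for words of length $n-1$. At least one arc is
drawn because $z\notin C_\emptyset$. \Cox

The nesting of the sets $Y_\alpha$ is what keeps the degrees small. Each slice
used is determined by coordinates of $z$ itself, so the intermediate points
never have to be computed.

\subsection{Merging of components}

Assume that the tower is admissible. For each $v\in C_\emptyset$ choose a
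finite set $E_v\subseteq T^{>h(v)}$, within distance $\zeta$ of $v$, that meets
every component of $T^{>h(v)}$ whose closure contains $v$. Put
\begin{equation} \label{eq:Gamma}
\exits:=\bigcup_vE_v,\qquad Z:=Q\cup\stops\cup\exits,\qquad
\Gamma:=\bigcup_{z\in Z}\Gamma(z).
\end{equation}
Let $\Gamma_+$ be $\Gamma$ together with the straight segments from each $v$ to
the points of $E_v$. These segments may leave $T$, but they will disappear in
the limit.

\begin{pr}[mergers are detected] \label{pr:merge}
Two points of $Z$ in the same component of $T^{\geq c}$ are in the same
component of $\Gamma_+^{\geq c}$.
\end{pr}

\Pf For two points of $Z$ in one component of $T$, define their merging height
to be the largest $c$ for which they lie in one component of $T^{\geq c}$. The
maximum exists because a decreasing intersection of compact connected sets is
connected. It suffices to prove the statement at the merging height. There are
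finitely many pairs, and we use induction in order of decreasing merging
height.

Take two distinct points with merging height $c$, and let $X$ be the component
of $T^{\geq c}$ containing them. Let $X_1,\ldots,X_r$ be the components of
$X^{>c}$. They are also components of $T^{>c}$.

Suppose that $p\in X\setminus C_\emptyset$ has height $c$. Either $g_1(p)<0$,
or $g_1(p)=0$ and $\partial g_1/\partial x_j(p)\neq0$ for some $j\geq2$. In the
first case $p$ is interior to $T$. In the second, $h$ and $g_1$ are part of a
coordinate system at $p$. In both cases some neighborhood of $p$ meets $T^{>c}$
in a connected set that has $p$ in its closure. Hence $p$ lies in exactly one
of the closures $\overline{X_i}$.

It follows that $X\setminus\bigcup_i\overline{X_i}$ is a finite open subset of
$X$. It is empty, since $X$ is connected and has more than one point. So the
sets $\overline{X_i}$ cover $X$, and two of them can meet only at points of
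$C_\emptyset$.

Call two points linked if they lie in one component of $\Gamma_+^{\geq c}$. Two
points of $Z\cap X_i$ are joined by a path in $X_i$. Their merging height thus
exceeds $c$, and they are linked by induction. Now let
$z\in Z\cap\overline{X_i}$ have height $c$. If $z\in C_\emptyset$, a segment
links it to a point of $E_z\cap X_i$. Otherwise Proposition~\ref{pr:ascent}
links it to a higher stop. Apart from its initial point, that path lies in one
component of $X^{>c}$ whose closure contains $z$, and this can only be $X_i$.

Thus all points of $Z\cap\overline{X_i}$ are linked. Since $X$ is connected,
any two of the $\overline{X_i}$ are joined by a chain of such sets in which
consecutive members meet. They meet in points of $C_\emptyset\subseteq Z$, so
all points of $Z\cap X$ are linked. \Cox

\begin{pr}[passage to the limit] \label{pr:limit}
For each $\zeta$ in a sequence tending to $0$, choose an admissible tower and
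exits, with $|Z|\leq N$. Suppose that the sets $\Gamma$ converge to $\Gamma_0$.
Then:
\begin{enumerate}
\item[(i)] $Q\subseteq\Gamma_0\subseteq V$;
\item[(ii)] two points of $Q$ in the same component of $V^{\geq c}$ are in the
same component of $\Gamma_0^{\geq c}$;
\item[(iii)] $\Gamma_0$ lies on a complex algebraic curve of degree at most
$2^{O(n^2)}(N+d)d^{n-2}$.
\end{enumerate}
\end{pr}

\Pf Part~(i) holds because $Q\subseteq\Gamma\subseteq T$ and $F\leq\zeta$ on
$T$. For~(ii), the two points lie in one component of $T^{\geq c}$, since
$V\subseteq T$. By Proposition~\ref{pr:merge} they lie in a compact connected
subset of $\Gamma_+^{\geq c}$. This set is within distance $\zeta$ of $\Gamma$.
A subsequential limit of these sets is therefore a connected subset of
$\Gamma_0^{\geq c}$ that contains both points.

For~(iii), let $\alpha$ have length $k-1$. The set $\slice(\alpha,j,z)$ lies in
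an affine space of dimension $k+1$. Its points are solutions there of
$g_1=\cdots=g_k=0$ at which the Jacobian has rank $k$. They lie on
one-dimensional components of the complex solution set, and these have total
degree at most $\kappa^k$. If $k=n-1$, the slice does not depend on $z$.
Counting also one line for each $z$, we see that $\Gamma$ lies on a curve of
degree at most $N+n!\,(N\kappa^{n-2}+\kappa^{n-1})$. Now apply
Lemma~\ref{lem:degrees}(ii). \Cox

\noindent{\sc Proof of Theorem~\ref{th:degree}:} For each $\zeta$ in a sequence
tending to $0$, take a tower as in Lemma~\ref{lem:generic} and exits with
$|E_v|\leq2$. By~\eqref{eq:count}, $|Z|\leq|Q|+2^{O(n^2)}d^n$. Pass to a
subsequence along which $\Gamma$ converges, and let $\XX$ be the curve of
Proposition~\ref{pr:limit}(iii). Two points of $Q$ in one component of
$V^{\geq c}$ lie in one component of $\XX\cap V^{\geq c}$. This set is
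semi-algebraic, so its components are path connected. \Cox

\section{Effective computation} \label{sec:computation}

The ascent paths were needed only for the proof. The algorithm writes down the
whole curve~\eqref{eq:Gamma} and takes its limit. We must avoid eliminating
quantifiers with $n$ free variables, which would cost $d^{O(n^2)}$. For this
reason a curve is handled through its projections to $\R^3$.

\subsection{Three subroutines}

Here and in Section~\ref{ss:compact}, the input is an integer polynomial
$F\geq0$ of degree at most $2d$ whose real zero set $V$ lies in $U$, together
with a nonempty set $Q\subseteq V$. We assume that $|Q|\leq q$, where $q\geq2$,
and that the points of $Q$ have representations of degree $\kappa^{O(n)}$. The
bound $\tau$ covers these representations too. A quantity is
\textbf{moderate} if it is $q^{O(1)}\kappa^{O(n)}$. Note that
$n!\leq\kappa^n$ and $\kappa^{O(n)}=2^{O(n^2)}d^{O(n)}$.

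\begin{lem}[choosing the tower] \label{lem:choose}
At expected cost $\kappa^{O(n)}$ one can find a rational $b$, and the
polynomials of its tower, such that the tower is admissible for all
sufficiently small $\zeta>0$.
\end{lem}

\Pf A set $C_\alpha$ is infinite exactly when one of its coordinate projections
contains an interval. For each coordinate, this is a formula with free
variables $(b,\zeta)$ and quantifier blocks of sizes $2$, $1$ and $n$. The
proof of Lemma~\ref{lem:generic} applies for every $\zeta>0$, so the
inadmissible pairs $(b,\zeta)$ form a set of measure zero. Let
$\Theta(b,\zeta)$ be the product of the nonzero polynomials in a
quantifier-free description of this set. The set has no interior, so $\Theta$
vanishes on it. By Theorem~\ref{th:tools}(ii) we may take $\deg\Theta<\Lambda$,
where $\Lambda=\kappa^{O(n^3)}$. We never compute $\Theta$.

Draw each $b_{ki}$ independently from $2\Lambda$ equally spaced rationals in
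the range~\eqref{eq:phi}. Each has $O(n^3\log\kappa)$ bits. By the
Schwartz--Zippel lemma, $\Theta(b,\cdot)$ is nonzero with probability at least
$1/2$, and then $b$ is as required.

For this $b$, compute the polynomials of the tower in $\Z[x,\zeta]$ by
expanding determinants and clearing denominators. The bit length of $g_{k+1}$
is at most twice the sum of those of $g_1,\ldots,g_k$, plus
$n^{O(1)}\log\kappa$. Degrees in $\zeta$ are at most $3^n$. So this step costs
$\kappa^{O(n)}$. With $b$ fixed, the formulas above have only $\zeta$ free. We
can therefore test $b$ at cost $\kappa^{O(n)}$, and draw again if it fails.
\Cox

\begin{lem}[parameters of high degree] \label{lem:eliminate}
Let $\Psi(x,t)$ be a conjunction of $O(n)$ polynomial conditions, where
$x\in\R^n$ and $t$ has a bounded number of coordinates. Suppose that the
degrees are at most $\kappa$ in $x$ and $\kappa^{O(n)}$ in $t$. Then the
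quantifier in $\exists x\,\Psi(x,t)$ can be eliminated at cost $\kappa^{O(n)}$.
\end{lem}

\Pf For each $t_i$, add $O(n)$ existentially quantified variables, subject to
$t_{i,0}=t_i$ and $t_{i,l+1}=t_{i,l}^\kappa$. Writing exponents in base
$\kappa$ turns each polynomial of $\Psi$ into one of total degree $O(n\kappa)$.
There is now one block of $O(n)$ variables, and the number of free variables is
bounded. Apply Theorem~\ref{th:tools}(ii). \Cox

A \textbf{graph in} a set $X\subseteq\R^n$ is a finite graph with a continuous
semi-algebraic map to $X$. Each edge is specified by $n$ coordinate functions
on a closed interval, and each of these by a quantifier-free formula in two
variables.

\begin{lem}[a curve from its projections] \label{lem:graph}
Let $\Gamma_0\supseteq Q$ be a compact semi-algebraic subset of $\R^n$ that
lies on a complex curve of moderate degree. Suppose that, for each integer
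linear map $L:\R^n\to\R^3$ with entries of moderate bit length, a
quantifier-free description of $L(\Gamma_0)$ can be found at moderate cost.
Then at moderate cost one can compute an embedded graph whose vertices include
$Q$ and whose image is $\Gamma_0$, less some isolated points outside $Q$.
\end{lem}

\Pf Let $D$ bound the degree of the complex curve, and put
$\ell_u:=\sum_iu^{i-1}x_i$. The form $\ell_u$ takes equal values at two given
distinct points for fewer than $n$ values of $u$. So for some positive integer
$u\leq nD$, it is nonconstant on each irreducible component and has finite
fibers. For some positive integer $w\leq nD^2$, the form $\ell_w$ then
separates the at most $D$ points of the generic fiber. Hence $(\ell_u,\ell_w)$
is injective outside finitely many fibers of $\ell_u$.

Search these ranges for a pair that has both properties on $\Gamma_0$. They can
be tested on the $n$ sets $\Gamma_j:=(\ell_u,\ell_w,x_j)(\Gamma_0)$. Each
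$\Gamma_j$ must have finite fibers over the first axis, and only finitely many
points of the first coordinate plane may have more than one preimage in
$\Gamma_j$. These tests use a bounded number of variables.

Compute a cylindrical decomposition for each $\Gamma_j$. Cut the first axis at
all their division points, at the exceptional fibers, and at $\ell_u(Q)$. Over
each remaining open interval, $(\ell_u,\ell_w)(\Gamma_0)$ is a disjoint union
of continuous branches, and each $x_j$ is a continuous function on each branch.
This splits $\Gamma_0$ into disjoint open arcs and finitely many points. The
endpoints of the arcs are found as limits, and are compared with each other and
with $Q$, one coordinate at a time. The points left over are isolated in
$\Gamma_0$. Each of these moderately many steps uses a bounded number of
variables. \Cox

\subsection{Compact algebraic sets} \label{ss:compact}

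\begin{alg}[a graph in $V$] \label{alg:1} ~
\begin{enumerate}
\item {\bf (tower)} Choose $b$ by Lemma~\ref{lem:choose}.
\item {\bf (stops)} Apply Theorem~\ref{th:tools}(i) over $\Z[\zeta]$ to each
$C_\alpha$.
\item {\bf (exits)} In the same way, sample each component of
$$\{(v,x)\in C_\emptyset\times T:\ x_1>v_1,\ |x-v|^2<\zeta^2\},$$
and put $x$ in $E_v$ for each sample point $(v,x)$.
\item {\bf (limit)} Define $\Gamma$ by~\eqref{eq:Gamma}, let $\Gamma_0$ be its
limit as $\zeta\downarrow0$, and apply Lemma~\ref{lem:graph} to $\Gamma_0$.
\end{enumerate}
\end{alg}

\begin{thm} \label{th:compact}
Algorithm~\ref{alg:1} has moderate expected cost. It returns a graph in $V$
whose vertices include $Q$. For every $c$, two points of $Q$ in the same
component of $V^{\geq c}$ are joined by a sequence of edges lying in
$V^{\geq c}$.
\end{thm}

\Pf Let $\zeta$ be small. Step~2 finds all the stops, because each $C_\alpha$
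is finite. Let $X$ be a component of $T^{>h(v)}$ with $v\in\overline X$. The
pairs $(v,x)$ with $x\in X$ form a nonempty open and closed subset of the set
in Step~3, so one of them is a sample point. The sets $E_v$ are therefore valid
exits. Steps~1--3 have expected cost $\kappa^{O(n)}$. They give a moderate
number of points, each of the form~\eqref{eq:rur} with degree $\kappa^{O(n)}$
in $(\theta,\zeta)$.

The sets $\Gamma$ form a bounded semi-algebraic family, so $\Gamma_0$ exists
and is semi-algebraic. By Proposition~\ref{pr:limit} it lies on a curve of
moderate degree. To apply Lemma~\ref{lem:graph} we must describe
$L(\Gamma_0)$. For $z\in Z$, the condition $y\in L(\slice(\alpha,j,z))$ reads
$$\exists x:\quad x\in M_\alpha,\quad J_{\alpha,j}(x)\neq0,\quad y=Lx,\quad
f_0(\theta,\zeta)\,x_i=f_i(\theta,\zeta)\ \ (i\in Y_{\alpha j}),$$
where $\theta$ is the root that represents $z$. Eliminate $x$ by
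Lemma~\ref{lem:eliminate}, with $t=(y,\theta,\zeta)$. Then impose the
conditions that specify $\theta$, and eliminate $\theta$. Finally, restrict to
$\zeta>0$, take the closure in the variables $(y,\zeta)$, and set $\zeta=0$.
Everything after the first elimination uses a bounded number of variables. The
remaining part of $\Gamma(z)$ is treated in the same way. Since $L$ commutes
with Hausdorff limits, the union of the results is $L(\Gamma_0)$.

By Proposition~\ref{pr:limit}(ii), two points of $Q$ in one component of
$V^{\geq c}$ are joined by a simple path in $\Gamma_0^{\geq c}$. A simple path
between vertices of an embedded graph consists of whole edges. \Cox

\subsection{Arbitrary semi-algebraic sets}

Let $S\subseteq\R^n$ be defined by a quantifier-free formula in integer
polynomials $P_1,\ldots,P_s$ of degree at most $d$. For a sign vector $\sigma$,
the \textbf{cell} $S_\sigma$ is the set on which these polynomials have signs
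$\sigma$. A \textbf{piece} is a component of a cell contained in $S$. There are
$(sd)^{O(n)}$ nonempty cells, and Theorem~\ref{th:tools}(i) lists them. The
formula is evaluated once for each, and we count an evaluation as one
operation. We first connect points within a piece, and then connect the pieces.

\begin{pr}[inside a cell] \label{pr:cell}
Let $Q_\sigma\subseteq S_\sigma$ be a nonempty set of at most $q$ points, with
representations of degree $(sd)^{O(n)}$. At expected cost
$q^{O(1)}2^{O(n^2)}(sd)^{O(n)}$ one can compute a graph in $S_\sigma$ whose
vertices include $Q_\sigma$, in which each component meets $Q_\sigma$, and in
which points of $Q_\sigma$ from the same component of $S_\sigma$ are connected.
\end{pr}

\Pf We use the stereographic projection $x=y/(1-y_0)$ from the sphere
$y_0^2+|y|^2=1$. Put
$$\hat P_i:=(1-y_0)^dP_i\Big(\frac y{1-y_0}\Big),\qquad
G:=(1-y_0)\prod_{\sigma_i\neq0}\hat P_i^{\,2}.$$
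Let $H$ be the sum of the absolute values of the coefficients of $G$, and
define
$$V:=\{(h,y_0,y)\in\R^{n+2}:\ y_0^2+|y|^2=1,\ Hh=G,\
\hat P_i=0\mbox{ whenever }\sigma_i=0\}.$$
This set is compact, and its equations have degree at most $2sd+1$. After
scaling by $1/2$ it lies in the open cube. Stereographic projection maps
$V^{>0}$ homeomorphically onto the set where $P_i$ vanishes exactly when
$\sigma_i=0$. The cell $S_\sigma$ is open and closed in that set.

Lift $Q_\sigma$ to $V$ and run Algorithm~\ref{alg:1}. Two points in one
component of $S_\sigma$ are joined by a path, so their lifts lie in one
component of $V^{\geq c}$ for some $c>0$. By Theorem~\ref{th:compact} they stay
connected when we delete all vertices and closed edges that meet $\{h=0\}$.
Keep the components that contain a lifted point, and project them back. \Cox

Call a piece $A$ \textbf{adjacent} to a piece $B$ if $\overline A$ meets $B$.
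There are finitely many pieces, so the components of $S$ are the unions of the
classes of the equivalence relation that adjacency generates.

\begin{pr}[bridges] \label{pr:bridge}
At cost $(sd)^{O(n)}$ one can compute a set of paths in $S$ that contains a
path from $A$ to $B$ whenever $A$ is adjacent to $B$. Each path has two edges,
and its endpoints have representations of degree $(sd)^{O(n)}$.
\end{pr}

\Pf For each ordered pair of cells $S_\sigma,S_{\sigma'}$ in $S$, sample over
$\Z[\delta,\ee]$ the components of
$$\Omega:=\{(x,y)\in S_\sigma\times S_{\sigma'}:\ |x-y|^2\leq\ee,\
\delta|y|^2\leq1,\ P_i(y)^2\geq\delta\mbox{ whenever }\sigma'_i\neq0\}.$$
Fix a sample point, given as in~\eqref{eq:rur}. Take a cylindrical
decomposition of $(\delta,\ee,\theta)$-space adapted to $\delta$, $\ee$, $f_0$,
to $f$ and its derivatives in $\theta$, and to the numerators obtained by
substituting the point into the conditions for $\Omega$. The induced
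decomposition of the plane has a region
$\Delta=\{0<\delta<\delta_1,\ 0<\ee<e(\delta)\}$. Over $\Delta$, the sample
point $(x,y)$ is continuous and lies in $\Omega$. It therefore stays in a
single product $A\times B$ of pieces.

Two applications of Cauchy's root bound give a rational point
$(\delta_0,\ee_0)\in\Delta$. Fix $\delta=\delta_0$ and let $\ee$ decrease from
$\ee_0$ to $0$. The point $y$ stays in a compact subset of $S_{\sigma'}$, so it
converges to a point of $B$. The point $x$ has the same limit. The two arcs and
their common limit form a path in $A\cup B\subseteq S$, which we output.

Finally, suppose that $A$ is adjacent to $B$. For small $\delta$ and every
$\ee>0$, the set $\Omega\cap(A\times B)$ is nonempty, open and closed in
$\Omega$. So the pair $(A,B)$ arises from some sample point. \Cox

\begin{alg}[a roadmap for $(S,Q)$] \label{alg:2} ~
\begin{enumerate}
\item List the cells in $S$ and sample every piece.
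\item Compute the bridges of Proposition~\ref{pr:bridge}.
\item Mark the sample points, the endpoints of the bridges, and the points of
$Q$.
\item Apply Proposition~\ref{pr:cell} to the marked points of each cell in $S$.
\item Return these graphs and the bridges, glued at the marked points.
\end{enumerate}
\end{alg}

\begin{thm} \label{th:main}
Let $S\subseteq\R^n$ be any semi-algebraic set defined by a quantifier-free
formula in $s$ integer polynomials of degree at most $d$. Let $Q\subseteq S$
have at most $q$ points, where $q\geq2$, with representations of degree
$(sd)^{O(n)}$. Algorithm~\ref{alg:2} returns a graph in $S$ whose vertices
include $Q$ and whose components correspond bijectively to those of $S$. Its
image is a roadmap for $(S,Q)$. The output is always correct, and the expected
cost is
$$q^{O(1)}\,2^{O(n^2)}\,(sd)^{O(n)}.$$
\end{thm}

\Pf The graph maps into $S$, so it cannot join different components of $S$.
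Every piece contains a marked point, and so does every component of the graph.
The marked points of one piece are connected by Proposition~\ref{pr:cell}, and
those of adjacent pieces are connected through a bridge. This proves the
bijection. There are $(sd)^{O(n)}$ cells and $q+(sd)^{O(n)}$ marked points,
whose representations have degree $(sd)^{O(n)}$ and coefficients of
$\tau(sd)^{O(n)}$ bits. The cost follows from the two propositions. \Cox

\begin{remark}[a deterministic version]
If only arithmetic operations are counted, as in~\cite{BR,SS17,PSS}, the same
bound holds without randomness. The one random choice is in
Lemma~\ref{lem:choose}. Let $H\geq2$ bound the coefficients of $F$. By
Theorem~\ref{th:tools}(ii) we may enlarge $\Lambda=\kappa^{O(n^3)}$ so that
$\Theta$ has integer coefficients bounded by $H^\Lambda$. Put
$u:=(4nH)^\Lambda$, and let the entries of $b$ be
$u^{-1},u^{-\Lambda},u^{-\Lambda^2},\ldots$. Distinct monomials in $b$ of
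degree less than $\Lambda$ become distinct powers of $1/u$, so Cauchy's bound
shows that $\Theta(b,\cdot)\neq0$. Repeated squaring computes $b$ with
$n^{O(1)}\log\kappa$ multiplications. The operation counts of the other steps
do not depend on bit lengths, although the integers are now longer.
\end{remark}

\subsubsection*{Discussion of small degrees}

The factor $2^{O(n^2)}$ arises because the degree bound triples at each of the
$n$ levels of the tower. For general semi-algebraic sets it is absorbed by the
earlier bound $d^{O(n^2)}$, although~\cite{BPR00} has a sharper constant in the
exponent of $s$. For algebraic sets whose degree is, say, polynomial in $n$,
the bounds of~\cite{BR,SS17,PSS} remain better than ours. We do not know
whether roadmaps of degree $(nd)^{O(n)}$ exist in that range. For fixed $n$,
Theorem~\ref{th:degree} and Example~\ref{eg:lower} place the exponent of $d$
needed to connect two points between $n-1$ and $2n-2$. Its exact value remains
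to be found.

\end{document}
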